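# A Jordan curve in ℝ³ that bounds embedded minimal surfaces of every large genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a real-analytic Jordan curve in ℝ³ that bounds an embedded orientable minimal surface of every sufficiently large genus. All nearby smooth curves do the same. The proof rests on a desingularization theorem that requires no symmetry. As a second application, a generic metric of positive Ricci curvature on S³ has a sequence of connected embedded minimal surfaces that equidistribute individually.

## 1. Introduction

### The finiteness problem

A classical question about Plateau's problem asks whether a smooth Jordan curve in ℝ³ can bound infinitely many minimal surfaces.

Finiteness is known in restricted classes. An analytic Jordan curve bounds finitely many least-area discs (Tomi [To]). A smooth one bounds finitely many oriented area-minimizing surfaces (Hardt–Simon [HS]). A generic one bounds finitely many minimal discs (Böhme–Tromba [BT]).

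Each previous example of infinitude that I know of gives up one of the hypotheses.

- The Jordan curves of Courant and Fleming [Co, Fl] have a singular point.
- The smooth boundaries of Morgan [M2] and Gulliver–Hildebrandt [GH] have four and three components.
- Morgan's analytic Jordan curve [M1] lies in ℝ⁴.
- Bernstein and Ketover [BK] recently gave the first analytic Jordan curve bounding embedded minimal surfaces of infinitely many topological types. It is a great circle in S³, and the surfaces are non-orientable.

All the smooth examples in this list have a continuous symmetry group.

**Theorem A.** *There is a regular real-analytic Jordan curve $\Gamma_0\subset\mathbb R^3$ with the following property. Let $\Gamma$ be $\Gamma_0$, or any smooth curve sufficiently $C^3$-close to it. For every sufficiently large integer $N$, the curve $\Gamma$ bounds a compact, connected, orientable, embedded minimal surface of genus $N$, smooth up to the boundary.*

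Thus even generic finiteness fails when the genus is unrestricted. Theorem A does not address finiteness for a fixed topological type.

### Desingularization without symmetry

**Theorem B.** *Let $(M,g)$ be an oriented Riemannian 3-manifold. Let $F:\Sigma\to M$ be a smooth minimal immersion of a compact oriented surface, possibly disconnected and possibly with boundary. Assume:*

1. *Each point of $M$ has at most two preimages. When it has two, both are interior points and the two sheets are transverse.*
2. *No nonzero Jacobi field on $\Sigma$ vanishes on $\partial\Sigma$.*

*Let $m$ be the number of double curves and $I$ the Morse index of $\Sigma$. For every large $N$ there is a compact embedded minimal surface $S_N$ with boundary $F(\partial\Sigma)$. Topologically, it is obtained by replacing a neighbourhood of each double curve by $N$ periods of a Scherk tower, so*
$$\chi(S_N)=\chi(\Sigma)-2mN .$$
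*As $N\to\infty$, $S_N\to F(\Sigma)$ as varifolds, and smoothly away from the double curves. Moreover*
$$I+m(2N-1)\le \operatorname{index}S_N\le \operatorname{index}S_N+\operatorname{nullity}S_N\le I+2mN .$$

Scherk desingularizations go back to Traizet [Tr] and Kapouleas [K1], who use periodicity or symmetry along the intersection curve. Kapouleas announced a general theorem and outlined a proof [K2, Theorem 3.1]. To my knowledge a complete proof has not appeared. His statement has an additional nondegeneracy hypothesis, for the surface cut along the double curves, which is not needed here. For the different operation of doubling, Chu and Stern [CS] proved a theorem without symmetry for index-one surfaces in generic metrics.

### Equidistribution and scarring

For a closed surface $S$, let $\mu_S$ be its area measure divided by its area.

**Theorem C.** *Let $M$ be a closed connected 3-manifold with $H_1(M;\mathbb Z/2)=0$, and let $g$ be a $C^\infty$-generic metric of positive Ricci curvature. Every measure in the closed convex hull of*
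$$\{\mu_S: S\text{ a closed embedded minimal surface}\}$$
*is a weak limit of measures $\mu_{S_j}$, where the $S_j$ are connected closed embedded minimal surfaces with area tending to infinity. In particular this holds for the normalized volume of $M$, and for each single $\mu_S$.*

Marques, Neves and Song [MNS] proved generic equidistribution on average over a sequence of surfaces. Song and Zhou [SZ] proved generic scarring along stable surfaces. Their results hold in more general manifolds. In Theorem C the surfaces equidistribute individually, and scarring occurs along unstable surfaces.

### Method

The starting point is the method of Nguyen's paper on self-shrinkers [Ng]. One inserts a bent, scaled Scherk tower, uses the Gauss map to turn its Jacobi operator into $\Delta_{S^2}+2$, and applies the inverse function theorem. In [Ng], symmetry reduces the problem to one period. Here we apply the Gauss map to each half-period separately, in the spirit of the Neumann bracketing of Montiel and Ros [MR]. This leads to a uniform spectral gap, apart from one eigenvalue per double curve. Those eigenvalues correspond to sliding the handles along the curves, and we treat them variationally.

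We first build approximate solutions of arbitrarily high order, a strategy used for example in [MMP]. Forces are balanced by tilting the wings, as in [K1]. The size of the handles must vary along the curve. It is determined by a conservation law analogous to Whitham's conservation of wave action [Wh].

## 2. Preliminaries

### Conventions

Normal displacements and mean curvature are sections of the normal line bundle. We write them as functions after a local choice of unit normal $\nu$. Put $A(e,e')=\langle\nabla_ee',\nu\rangle$ and $H=\operatorname{tr}A$. A normal variation with speed $f$ changes area at the rate $-\int Hf$ and changes $H$ at the rate $Lf$. Here
$$L=\Delta+|A|^2+\operatorname{Ric}(\nu,\nu),\qquad Q(u,w)=\int \nabla u\cdot\nabla w-(|A|^2+\operatorname{Ric}(\nu,\nu))uw .$$
We write $Q(u)=Q(u,u)$.

Moving a surface by the flow of a vector field $X$ is equivalent to pulling back the metric. With $h=\mathcal L_Xg$, this gives
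$$L\langle X,\nu\rangle+X^{\top}(H)=-\langle h,A\rangle+\tfrac12h(\nu,\nu)H+O(|\nabla h|).\tag{1}$$
The right side is the variation of $H$ under the variation $h$ of the metric.

### Scherk towers

For $0<\alpha<\pi/2$ and $k>0$, the Scherk tower is the minimal surface
$$\cos^2\!\alpha\,\cosh\frac{k\xi_1}{\cos\alpha}-\sin^2\!\alpha\,\cosh\frac{k\xi_2}{\sin\alpha}=\cos\theta,\qquad\theta=k\xi_3 .$$
We call the $\xi_3$-direction vertical and usually take $\theta$ modulo $2\pi$. The following facts are standard [K1, K2, Ng].

**(S1)** Outside a compact set the tower consists of four *wings*. They are graphs over the vertical half-planes with directions $(\pm\cos\alpha,\pm\sin\alpha)$. At distance $r$ along a wing, the height is a constant plus $O(e^{-kr})$, with all derivatives, and $|A|$ is comparable to $e^{-kr}$. The limiting normals $\nu^{(1)},\dots,\nu^{(4)}$ span the horizontal plane. Opposite wings have opposite limiting normals.

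**(S2)** The tower is invariant under the three coordinate reflections. It is symmetric about each plane $\theta\in\pi\mathbb Z$ and meets these planes orthogonally. The function $\nu_3$ is $\sin\theta$ times a nowhere vanishing function.

**(S3)** The Gauss map is a diffeomorphism onto $S^2$ minus four equatorial points. It pulls the round metric back to $\frac12|A|^2$ times the induced metric. Each half-period $j\pi\le\theta\le(j+1)\pi$ maps onto a closed hemisphere minus those points.

### The towers along a double curve

Let $\gamma$ be a double curve. All local constructions below are made at each double curve.

The two sheets along $\gamma$ are two-sided. They are not interchanged on going around $\gamma$, because the orientation of $(\gamma',\nu,\nu')$ orders them. Hence there are coordinates $(s,x_1,x_2)$ near $\gamma$, with $|x_i|<4\delta$, such that:

- $s$ is arclength on $\gamma=\{x=0\}$;
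- the sheets are $\{x_1=0\}$ and $\{x_2=0\}$;
- along $\gamma$, the fields $\partial_{x_1},\partial_{x_2}$ are unit vectors orthogonal to $\partial_s$.

Freeze the coefficients of $g$ at $(s,0)$. This gives a Euclidean space with coordinates $(\xi_3,y_1,y_2)$. In it, take the Scherk tower with parameter $k$ whose wings are parallel to the four coordinate half-planes, with the $\xi_1$-axis along $\partial_{y_1}+\partial_{y_2}$. Regard it as a subset $T_{s,k}$ of $\{(y,\theta)\}=\mathbb R^2\times S^1$. By scaling,
$$\int_{T_{s,k}}\nu_3^2\,dA=c(s)k^{-2}\tag{2}$$
for a smooth function $c(s)>0$. Define $k_0(s)>0$ by
$$c(s)k_0(s)^{-2}=\text{constant},\qquad \int_\gamma k_0\,ds=2\pi .$$
Put $T_s=T_{s,k_0(s)}$, and let $L_0$ be its Jacobi operator.

On the wings we use coordinates $(r,\theta)$, where $r=|y_1|$ or $|y_2|$ and $r\ge R_0$. Extend $r$ smoothly to the rest of $T_s$ with $1\le r\le R_0$. Let $\chi(r)$ be a cutoff that vanishes near $\{r\le R_0\}$ and equals $1$ for $r\geq R_0+1$.

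Let $\widehat\Sigma$ be $\Sigma$ cut along the preimages of the double curves. It has four new boundary circles for each $\gamma$. On their collars we use coordinates $(s,d)$, where $d=|x_1|$ or $|x_2|$. Wings and collars will be matched by $d=\varepsilon r$.

An **outer function** is a smooth function on $\widehat\Sigma\times[0,\varepsilon_0]$.

An **inner function** is a smooth function of $s$, $Y\in T_s$ and $\varepsilon\in[0,\varepsilon_0]$ that decays as follows: for some $\mu>0$, the function and all its derivatives in $(s,r,\theta,\varepsilon)$ are $O(e^{-\mu r})$ on the wings.

A function is **asymptotically constant** if it is an inner function plus $\chi v_\infty(s,\varepsilon)$, with one smooth function $v_\infty$ for each wing.

**Lemma 1.** *Let $f$ be inner and independent of $\varepsilon$, with $\int_{T_s}f\nu\,dA=0\in\mathbb R^3$ for all $s$. Then $L_0w=f$ has an asymptotically constant solution.*

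*Proof.* Fix $\beta>0$ smaller than $\min k_0$ and than the decay rate of $f$. Let $B^j$ be the weighted space $e^{-\beta r}C^{j,1/2}(T_s)$. Let $B^j_+$ be its sum with the span of the four wing cutoffs. Consider $L_0:B_+^{j+2}\to B^j$.

By (S3), the equation $L_0w=f$ is equivalent to
$$(\Delta_{S^2}+2)w=2f/|A|^2 .$$
Bounded solutions of the homogeneous equation extend over the punctures. So the kernel consists of the functions $V\cdot\nu$ with $V\in\mathbb R^3$. By Green's formula, the range is orthogonal to these functions.

Conversely, let $f\in B^j$ be orthogonal to them. By (S1), $f/|A|^2\in L^p(S^2)$ for some $p>1$. There is therefore a solution in $W^{2,p}(S^2)$, and it is bounded. On each wing its flat Laplacian is $O(e^{-\beta r})$. Fourier series in $\theta$ and Schauder estimates give $w\in B_+^{j+2}$.

It follows that
$$(w,V)\longmapsto\Big(L_0w+|A|^2V\cdot\nu,\ \int|A|^2w\nu\Big)$$
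is an isomorphism $B^{j+2}_+\times\mathbb R^3\to B^j\times\mathbb R^3$. Identify nearby towers by diffeomorphisms that preserve $(r,\theta)$ on the wings. These isomorphisms then depend smoothly on $s$, for every $j$. The preimage of $(f,0)$ has $V=0$ and gives the required solution. ∎

## 3. Approximate solutions of every order

### The surfaces

A **datum** $(k,\Phi,U,v)$ consists of the following objects, smooth in $\varepsilon\in[0,\varepsilon_0]$:

- a positive function $k(s,\varepsilon)$ with $\int_\gamma k\,ds=2\pi$;
- diffeomorphisms $\Phi_\varepsilon$ of $M$ that fix $F(\partial\Sigma)$ pointwise;
- an outer function $U$ that vanishes on all of $\partial\widehat\Sigma$;
- an asymptotically constant function $v$.

At $\varepsilon=0$ we require $(k,\Phi,U,v)=(k_0,\mathrm{id},0,0)$. We work in the metric $g_\varepsilon=\Phi_\varepsilon^*g$ and apply $\Phi_\varepsilon$ at the very end. We decrease $\varepsilon_0$ whenever necessary.

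Fix a smooth family of vector fields $\mathbf n$ along $T_s\subset\mathbb R^2\times S^1$ with $\langle\mathbf n,\nu\rangle>0$. On each wing, let $\mathbf n$ be the transverse coordinate field $\pm\partial_{y_2}$ or $\pm\partial_{y_1}$. Let $q(s,r,\theta)$ be the height of the wing in this direction, and $q_\infty(s)$ its limit. Graphs over $\widehat\Sigma$ are taken along a fixed family of transverse curves, which near $\gamma$ are the corresponding coordinate lines.

Define a hypersurface $W$ in the variables $(s,x,\theta)$. Where $\varepsilon r\le\delta$, it consists of the points $(s,\varepsilon y',\theta')$ with
$$(y',\theta')=Y+\big(v+\varepsilon^{-1}\chi\, U(s,\varepsilon r,\varepsilon)\big)\mathbf n,\qquad Y\in T_s .\tag{3}$$
The coefficient of $\mathbf n$ is smooth at $\varepsilon=0$, because $U$ vanishes at $d=0$. Continue each wing as the graph of
$$U+\varepsilon\zeta(d)(q+v),$$
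where $\zeta$ is a cutoff with $\zeta=1$ for $d\le\delta$ and $\zeta=0$ for $d\ge2\delta$.

Let $\varphi$ be a primitive of $k$ in $s$. For $t=(t_1,\dots,t_m)\in(\mathbb R/2\pi\mathbb Z)^m$, define the surface $S_t$ near the $i$-th double curve by
$$\{(s,x):(s,x,\vartheta(s))\in W\},\qquad \vartheta(s)=\varphi(s)/\varepsilon+t_i .$$
Elsewhere $S_t$ is the graph of $U$.

These slices are smooth. Indeed, let $G(s,y,\theta)$ be a local defining function of $W$ with $d_{y,\theta}G\ne0$. The defining function of the slice has differential $\varepsilon^{-1}(kG_\theta+\varepsilon G_s,G_y)\neq0$.

The construction makes sense locally in $s$ for all small $\varepsilon>0$. It closes up when $\varepsilon=1/N$. In that case $S_t$ is embedded: for bounded $r$ it is a small perturbation of a scaled tower, and elsewhere it is a graph of small slope over $\widehat\Sigma$. It has the boundary and topology stated in Theorem B. Its area within distance $d$ of $\gamma$ is $O(d+\varepsilon)$, so it converges to $F(\Sigma)$ as a varifold.

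As $t_i$ varies, the slices foliate $W$. We may therefore regard their geometric quantities as functions of $(s,Y,\varepsilon)$. Write the normal velocity of $t_i\mapsto S_t$ as $-\varepsilon z_i$. The function $z=z_i$ vanishes for $d\ge2\delta$. Define measures $d\mathfrak m$ on $T_s$ by
$$dA\,dt_i=\varepsilon\,d\mathfrak m\,ds .$$

In the next lemma the datum may depend smoothly on an additional small parameter $\lambda$. In that case it is required to equal $(k_0,\mathrm{id},0,0)$ only at $\varepsilon=\lambda=0$.

**Lemma 2.** *The mean curvature of the slices is*
$$H=\chi H^{o}+\varepsilon^{-1}H^{i},$$
*where $H^o$ is outer and $H^i$ is inner. Moreover:*

- *$H^o$ is the $g_\varepsilon$-mean curvature of the graph of $P=U+\varepsilon\zeta(q_\infty+v_\infty)$.*
- *At $\varepsilon=0$, $H^i$ is the mean curvature of the surface $\{Y+(v+\chi r\,\partial_dU|_{d=0})\mathbf n\}$, with $\xi_3=\theta/k$, in the flat metric obtained by freezing $\Phi_0^*g$ at $(s,0)$.*
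- *The function $z$ is inner. The components of $\nu$ and the density of $d\mathfrak m$ have the form $\chi\cdot\text{outer}+\text{inner}$. The components of $A$ have the same form as $H$.*

*All these functions depend smoothly on $\lambda$, with the same bounds on derivatives.*

*Proof.* In the frame $(\varepsilon\partial_s,\partial_y)$, the metric $\varepsilon^{-2}g_\varepsilon$ has coefficients that are smooth functions of $(s,\varepsilon y,\varepsilon)$. On functions of $(s,y,\theta)$ evaluated at $\theta=\vartheta(s)$, the field $\varepsilon\partial_s$ acts as $\varepsilon\partial_s+k\partial_\theta$. So for bounded $r$ the quantities $\nu,\varepsilon A,\varepsilon H,z,d\mathfrak m$ are smooth up to $\varepsilon=0$. Their values there are those of the frozen surface.

Far out on a wing the height is $P(s,d,\varepsilon)+\varepsilon p(s,r,\theta,\varepsilon)$, with $p$ inner. Its first derivatives on a slice are $\partial P+\text{inner}$. Its second derivatives are $\partial^2P+\varepsilon^{-1}\,\text{inner}$. Both $A$ and $H$ are affine in the second derivatives, with coefficients that are smooth in the position and the first derivatives.

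Subtract the corresponding quantity for $P$, multiply by $\varepsilon$, and apply the fundamental theorem of calculus. The result is a sum of inner functions, multiplied by smooth functions of $(s,\varepsilon r,\varepsilon)$ and of inner functions. It vanishes for $\varepsilon r\ge2\delta$. Each $\varepsilon$-derivative at fixed $r$ costs at most a factor $r$, which the exponential decay absorbs. So the result is inner.

The same argument applies to $\nu$ and $d\mathfrak m$. Finally, on a wing $z$ is $-\partial_\theta p$ times the normal component of the transverse coordinate field. ∎

### A conservation law

Define
$$J(s,\varepsilon)=\int_{T_s}z\;ds(\nu)\,d\mathfrak m .$$
By Lemma 2, $J$ is smooth up to $\varepsilon=0$. If the frozen surface and metric are those of $T_{s,k}$, then at $\varepsilon=0$ we have $z=\nu_3/k$ and $d\mathfrak m=k\,dA$. In that case (2) gives
$$J(s,0)=c(s)k^{-2}.\tag{4}$$

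**Lemma 3.** $\displaystyle \varepsilon\,\partial_sJ=-\int_{T_s}(H^i+\varepsilon\chi H^o)\,z\,d\mathfrak m .$

*Proof.* Let $\psi(s)$ be a test function with small support. The integral of $\psi$ over the part of $S_t$ with $\varepsilon r\le3\delta$ is periodic in $t_i$. The surface does not move near $\varepsilon r=3\delta$. Integrating the first variation over one period gives
$$\iint\big(\psi'\,ds(\nu)-\psi H\big)z\,d\mathfrak m\,ds=0 .$$
Now integrate by parts in $s$. ∎

### The induction

**Proposition 4.** *For each $\ell\ge1$ there is a datum for which $H^o$, $H^i$ and $\partial_sJ$ are divisible by $\varepsilon^\ell$.*

By Taylor's formula, the quotients of $H^o$ and $H^i$ are again outer and inner.

*Proof.* For $\ell=1$, take $(k_0,\mathrm{id},0,0)$. The claim follows from Lemma 2, (4) and the choice of $k_0$.

Suppose the claim holds for $\ell$. Let $e^o,e^i$ be the coefficients of $\varepsilon^\ell$ in $H^o,H^i$. The left side of Lemma 3 is $O(\varepsilon^{\ell+1})$, so
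$$\int_{T_s}e^i\nu_3\,dA=0\quad\text{for all }s.\tag{5}$$

We make four modifications. Each time we vary the datum with a parameter $\lambda$ and then set $\lambda=\varepsilon^\ell$. This leaves all coefficients of order less than $\ell$ in $H^o,H^i,J$ unchanged. It changes their coefficients of order $\ell$ by their $\lambda$-derivatives at $\varepsilon=\lambda=0$, which we read off from Lemma 2.

*Step 1: balancing.* Add $\lambda\dot U$ to $U$, where $\dot U$ vanishes on $\partial\widehat\Sigma$ and $\partial_d\dot U=a_j(s)$ on the $j$-th new boundary circle. This adds $L_0w$ to $e^i$, where $w=\chi r a_j\langle\mathbf n,\nu\rangle$ on the $j$-th wing. Green's formula gives
$$\int_{T_s}\nu\,L_0w\,dA=\frac{2\pi}{k_0}\sum_{j=1}^4a_j\langle\mathbf n,\nu^{(j)}\rangle\,\nu^{(j)} .$$
The limiting normals of two adjacent wings form a basis of the horizontal plane. In view of (5), we can therefore choose smooth $a_j$ so that afterwards
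$$\int_{T_s}e^i\nu\,dA=0\quad\text{for all }s.\tag{6}$$

*Step 2: the outer error.* The new boundary circles are noncharacteristic for the Jacobi operator $L_\Sigma$. Solve the Cauchy problem there in formal power series in $d$, and apply Borel's lemma. This gives $w\in C^\infty(\widehat\Sigma)$, supported in the collars, such that $w=\partial_dw=0$ on the new circles and $e^o+L_\Sigma w$ vanishes there to infinite order.

Thus $e^o+L_\Sigma w$ is smooth on the uncut surface $\Sigma$. By hypothesis 2 there is a smooth $f$ on $\Sigma$ with
$$L_\Sigma f=-(e^o+L_\Sigma w),\qquad f|_{\partial\Sigma}=0 .$$
By transversality there is a compactly supported vector field $X$ on $M$ with $\langle X,\nu\rangle=f$ on $\Sigma$ and $X=0$ on $F(\partial\Sigma)$. Near $\gamma$, one prescribes its $\partial_{x_2}$-component on $\{x_2=0\}$ and its $\partial_{x_1}$-component on $\{x_1=0\}$.

Replace $\Phi_\varepsilon$ by $\Phi_\varepsilon\circ\exp(\lambda X)$, and vary $U$ with normal speed $w$. This makes $e^o=0$.

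The variation of $U$ does not change $e^i$, since $\partial_dw=0$ at $d=0$. The variation of $\Phi$ changes the frozen metric by a constant tensor $h$. By (1), it adds $-\langle h,A\rangle$ to $e^i$. The vector-valued function $\langle h,A\rangle\nu$ is odd under the symmetry $\xi\mapsto-\xi$ of the tower. Its integral vanishes, so (6) still holds.

*Step 3: the inner error.* By (6) and Lemma 1, there is an asymptotically constant $\dot v$ with $L_0(\langle\mathbf n,\nu\rangle\dot v)=-e^i$. Add $\lambda\dot v$ to $v$. This makes $e^i=0$. It does not change $e^o$, because $v_\infty$ enters $P$ with a factor $\varepsilon$.

*Step 4: the period.* Let $J_\ell(s)$ be the present coefficient of $\varepsilon^\ell$ in $J$. Put
$$\kappa=\frac{k_0^3}{2c(s)}\,(J_\ell-C_\ell),$$
with the constant $C_\ell$ chosen so that $\int_\gamma\kappa\,ds=0$.

Write $T_{s,k_0+\lambda\kappa}$ as a graph over $T_s$ in the direction $\mathbf n$. Let $\dot v$ be the $\lambda$-derivative of its height at $\lambda=0$. By (S1), $\dot v$ is asymptotically constant. Add $\lambda\kappa$ to $k$ and $\lambda\dot v$ to $v$.

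To first order in $\lambda$, the frozen surfaces are the minimal surfaces $T_{s,k_0+\lambda\kappa}$. Hence $e^i$ remains zero, and so does $e^o$. By (4), $J_\ell$ changes by $-2c(s)k_0^{-3}\kappa$, and so becomes constant. This proves the claim for $\ell+1$. ∎

## 4. The spectrum of the Jacobi operator

Fix a datum with $\ell=10$. Let $\varepsilon=1/N$ be small and write $S=S_t$. From now on $c,C$ denote positive constants independent of $\varepsilon$ and $t$.

We have $H=O(\varepsilon^9)$ and $\nabla H=O(\varepsilon^8)$. The normal flow in $t_i$ has bounded velocity in the variables $(s,Y)$. Differentiating $H$ along it gives
$$Lz_i=O(\varepsilon^8).\tag{7}$$
The $z_i$ have disjoint supports, and $\|z_i\|^2_{L^2}$ is comparable to $\varepsilon$.

Fix $\mu>0$ smaller than the decay rates of the finitely many inner functions that occur. Put $\omega=e^{-\mu r}$ in the coordinate neighbourhoods of the double curves, and $\omega=0$ elsewhere. Set
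$$\rho=1+\omega/\varepsilon,\qquad\|u\|_\rho^2=\int_S\rho u^2 .$$
Then $|A|\le C\rho$ and $\int_S\rho\le C$.

### Cells

Put $R=\varepsilon^{-1/2}$, and define $s_j$ by $\vartheta(s_j)=j\pi$. The *cells* of $S$ are the sets
$$\{j\pi\le\vartheta\le(j+1)\pi,\ r\le R\}.$$
There are $2N$ cells for each double curve. Sums over $j$ run over all $2mN$ cells. Outside the cells, $|A|\le C$.

Dilate the region $\{|\vartheta-j\pi|\le\pi,\ r\le R\}$ by $1/\varepsilon$. Identify it with the corresponding part of the tower $T_{s_j}$ by projecting along a transverse field. We take this field horizontal near the planes $\theta\in\pi\mathbb Z$ and equal to $\mathbf n$ on the wings. By Lemma 2, under this identification:

- the metrics and the unit normals agree up to $O(\varepsilon r)$;
- the second fundamental forms agree up to $O(\varepsilon)$;
- $z$ agrees with $z_0=\nu_3/k_0$ up to $O(\varepsilon\omega)$ in $C^1$.

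We call these the *comparison estimates*. A subscript $0$ denotes a quantity on the tower. Recall that $Q$ is invariant under dilation.

The $j$-th cell is identified with a truncated half-period $P_j$. Its contribution to $\|u\|_\rho^2$ is comparable to $\int_{P_j}(\varepsilon^2+\varepsilon\omega)u^2\,dA_0$. Define
$$\Lambda_j(u)=\int_{P_j}|A_0|^2u\,dA_0,\qquad \|w\|_*^2=\int_{P_j}\big(|\nabla w|^2+\omega w^2\big)\,dA_0 .$$
On $P_j$, write
$$u=V_j\cdot\nu_0+w_j ,$$
where $V_j$ is a horizontal vector and $w_j$ is orthogonal in $L^2(|A_0|^2dA_0)$ to the horizontal components of $\nu_0$. Then
$$\varepsilon\sum_j|V_j|^2\le C\|u\|^2_\rho.\tag{8}$$
For horizontal $V$, the function $V\cdot\nu_0$ is odd under the half-turn about the vertical axis. Hence $\Lambda_j(V\cdot\nu_0)=0$. Finally, put
$$E(u)=\sum_j\|w_j\|_*^2+\int_{S\setminus\text{cells}}|\nabla u|^2 .$$

**Lemma 5.** *For all $u\in H^1(S)$,*
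$$cE(u)\le Q(u)+C\sum_j\Lambda_j(u)^2+C\|u\|^2_\rho .$$

*Proof.* Integration along a wing gives
$$\int_{\{r=r_1\}}w^2\,d\theta\le Cr_1\|w\|_*^2\qquad(R_0\le r_1\le R).\tag{9}$$
We claim that, for large $R$, every $w$ orthogonal as above to the horizontal components of $\nu_0$ satisfies
$$c\|w\|_*^2\le Q_0(w)+C\Lambda_j(w)^2.\tag{10}$$

Suppose not. Then there are $R_n\to\infty$, a convergent sequence of towers, and such functions $w_n$, with
$$\|w_n\|_*=1,\qquad \limsup Q_0(w_n)\le0,\qquad \Lambda(w_n)\to0 .$$
Pass to a local weak limit $w$ on a full half-period. By (9) and Rellich's theorem, the integrals of $w_n$ and $w_n^2$ against exponentially decaying weights converge.

By (S3), $w$ is an $H^1$ function on a hemisphere with $\int|\nabla w|^2\le2\int w^2$. It is orthogonal to the constants and to the two horizontal coordinates. These are the Neumann eigenfunctions with eigenvalues $0,2,2$, and the next Neumann eigenvalue is $6$. So $w=0$. Then $\int\omega w_n^2\to0$ and $\int|\nabla w_n|^2\to0$, a contradiction. This proves (10).

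The function $V_j\cdot\nu_0$ is a Jacobi field. By (S2) it satisfies the Neumann condition on the planes $\theta\in\pi\mathbb Z$. Its gradient at $r=R$ is exponentially small. Integration by parts and (9) give
$$|Q_0(u)-Q_0(w_j)|\le C\varepsilon\big(|V_j|^2+\|w_j\|_*^2\big).$$
By the comparison estimates, the contribution of the cell to $Q(u)$ differs from $Q_0(u)$ by at most
$$C\int_{P_j}\varepsilon r|\nabla u|^2+C\int_{P_j}(\varepsilon\omega+\varepsilon^2)u^2 .$$
The first term is at most $C\varepsilon|V_j|^2+C\varepsilon^{1/2}\|w_j\|_*^2$.

Now apply (10), sum over the cells, and use (8). Outside the cells the potential of $L$ is bounded. The lemma follows. ∎

### Passing to the limit

Let $\mathcal D$ be the space of smooth functions on $\Sigma$ that vanish on $\partial\Sigma$. For $f\in\mathcal D$, choose a vector field $X_f$ with normal component $f$, as in Step 2 above. We take it linear in $f$, zero on $F(\partial\Sigma)$, and orthogonal to each double curve along that curve. Define
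$$f_\varepsilon=g_\varepsilon(X_f,\nu)\quad\text{on }S .$$

**Lemma 6.** *For $f,f'\in\mathcal D$, as $\varepsilon\to0$,*
$$|Lf_\varepsilon|\le C_f\,\rho,\qquad Q(f_\varepsilon,f'_\varepsilon)\to Q_\Sigma(f,f'),\qquad\sum_j\Lambda_j(f_\varepsilon)^2\le C_f\,\varepsilon .$$

*Proof.* The first statement follows from (1).

For the second, consider the second derivative of the area of $S$ under the flow of $X_f$. Differentiating the first variation shows that it equals $Q(f_\varepsilon)+O(\|H\|_{C^1})$. It is also the integral over $S$ of a continuous function of the point and the tangent plane, and this function converges uniformly as $g_\varepsilon\to g$. Varifold convergence gives $Q(f_\varepsilon)\to Q_\Sigma(f)$. Now polarize.

Finally, on the $j$-th cell $f_\varepsilon=X_f(\gamma(s_j))\cdot\nu_0+O(\varepsilon r)$. Hence $\Lambda_j(f_\varepsilon)=O(\varepsilon)$, and there are $O(1/\varepsilon)$ cells. ∎

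**Lemma 7.** *Let $\varepsilon\to0$ along a sequence, with $t$ arbitrary. Let $u_\varepsilon\in H_0^1(S)$ have $E(u_\varepsilon)+\|u_\varepsilon\|_\rho^2$ bounded. After passing to a subsequence, there is $u\in H^1_0(\Sigma)$ such that for all $f\in\mathcal D$,*
$$\int_S u_\varepsilon f_\varepsilon\to\int_\Sigma uf,\qquad \limsup\|u_\varepsilon-f_\varepsilon\|_\rho\le C\|u-f\|_{H^1(\Sigma)} .$$
*The constant $C$ is independent of $f$.*

*Proof.* Remove $\{r<R/2\}$ from $S$. What remains is a graph over $\widehat\Sigma$ minus collars of width $\varepsilon^{1/2}/2$. The functions $u_\varepsilon$ are bounded in $H^1$ there, by (8) and the exponential decay of $\nabla\nu_0$.

Identify these regions with $\widehat\Sigma$ by diffeomorphisms that tend to the identity and preserve $s$. A subsequence converges weakly in $H^1(\widehat\Sigma)$ to some $u$. The functions and their boundary traces converge strongly in $L^2$.

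Let $V^\varepsilon(s)$ be the step function equal to $V_j$ on $[s_j,s_{j+1})$. By (9), the traces of the $w_j$ on $r=R/2$ have total squared $L^2(ds)$-norm at most $C\varepsilon R\,E(u_\varepsilon)$, which tends to zero. Therefore, on each of the four wings, $V^\varepsilon\cdot\nu^{(i)}$ converges in $L^2(\gamma)$ to the trace of $u$.

Since the $\nu^{(i)}$ span the horizontal plane, $V^\varepsilon$ converges in $L^2$ to some $V$. The trace of $u\nu$ on the $i$-th wing is $(V\cdot\nu^{(i)})\nu^{(i)}$. This is the same on opposite wings, so $u\in H_0^1(\Sigma)$. The trace theorem also gives
$$\|V-X_f\|_{L^2(\gamma)}\le C\|u-f\|_{H^1(\Sigma)}.\tag{11}$$

By (8) and (9),
$$\int_{\rm cells}u_\varepsilon^2\le C\varepsilon^2\sum_j\big(R|V_j|^2+R^2\|w_j\|_*^2\big)\to0 .$$
This proves the first assertion, and shows that $\|u_\varepsilon-f_\varepsilon\|_{L^2}\to\|u-f\|_{L^2}$.

The weight $\omega/\varepsilon$ tends uniformly to zero outside the cells. On the cells,
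$$\int\frac\omega\varepsilon(u_\varepsilon-f_\varepsilon)^2\le C\varepsilon\sum_j\Big(|V_j-X_f(\gamma(s_j))|^2+\|w_j\|_*^2+C_f\varepsilon^2\Big).$$
The upper limit of the right side is at most $C\|V-X_f\|^2_{L^2}$. Now use (11). ∎

### A positive subspace

Let $\mathcal E\subset\mathcal D$ be the span of the Dirichlet eigenfunctions of $-L_\Sigma$ with negative eigenvalues. Its dimension is $I$.

**Proposition 8.** *For small $\varepsilon$, we have $Q(u)\ge c\|u\|_\rho^2$ for all $u\in H_0^1(S)$ such that $\Lambda_j(u)=0$ for all $j$ and $\int uf_\varepsilon=0$ for all $f\in\mathcal E$. These conditions define a subspace of codimension at most $I+2mN$.*

*Proof.* Suppose not. Then there is a sequence of such functions $u_\varepsilon$ with $\|u_\varepsilon\|_\rho=1$ and $\limsup Q(u_\varepsilon)\le0$. By Lemma 5, Lemma 7 applies.

The limit $u$ is nonzero, by Lemma 7 with $f=0$. It is orthogonal to $\mathcal E$. Hypothesis 2 therefore gives $Q_\Sigma(u)>0$.

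For $f,f'\in\mathcal D$, integration by parts and Lemma 6 give
$$|Q(u_\varepsilon-f_\varepsilon',f_\varepsilon)|\le C_f\|u_\varepsilon-f'_\varepsilon\|_\rho .$$
Let $\varepsilon\to0$, and then let $f'\to u$ in $H^1$. We obtain $Q(u_\varepsilon,f_\varepsilon)\to Q_\Sigma(u,f)$.

Lemmas 5, 6 and 7 also give
$$\liminf Q(u_\varepsilon-f_\varepsilon)\ge-C\|u-f\|^2_{H^1},$$
with $C$ independent of $f$. Since $Q(u_\varepsilon)=Q(u_\varepsilon-f_\varepsilon)+2Q(u_\varepsilon,f_\varepsilon)-Q(f_\varepsilon)$, it follows that
$$\liminf Q(u_\varepsilon)\ge2Q_\Sigma(u,f)-Q_\Sigma(f)-C\|u-f\|^2_{H^1}.$$
Letting $f\to u$ gives $\liminf Q(u_\varepsilon)\ge Q_\Sigma(u)>0$, a contradiction. ∎

### A negative subspace

**Proposition 9.** *For small $\varepsilon$, there is a subspace of $H_0^1(S)$ of dimension $I+m(2N-1)$ on which $Q(u)\le-c\|u\|^2_{L^2}$.*

*Proof.* We slide the cells along the double curves by different amounts. Write $z=\sum z_i$. Let $a=(a_j)$ assign a number to each cell, with sum zero along each double curve. Put $D_j=a_j-a_{j-1}$, cyclically along each curve. The discrete Poincaré inequality gives, in $\ell^2$ norms,
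$$|a|\le C\varepsilon^{-1}|D|.\tag{12}$$

Let $\eta_\sigma(\theta)=\eta(\theta/\sigma)$, where $\eta$ is smooth, equals $0$ on $(-\infty,-1]$, and equals $1$ on $[1,\infty)$. Define
$$b=a_{j-1}+D_j\,\eta_\sigma(\vartheta-j\pi)\qquad\text{for }|\vartheta-j\pi|\le\pi/2 .$$
On the tower, $z_0$ vanishes on $\theta=j\pi$ and decays exponentially. Therefore
$$\int|\nabla\eta_\sigma(\theta-j\pi)|^2z_0^2\le C\sigma ,$$
and $\eta_\sigma(\theta-j\pi)z_0\to1_{\{\theta>j\pi\}}z_0$ in $H^1_{\rm loc}$ as $\sigma\to0$.

Choose a bump function $\psi(r,\theta)\ge0$ on one wing, supported in $\{R_0<r<R_0+1,\ |\theta|<1\}$ and not identically zero on $\theta=0$. Put $\psi_j=\pm\psi(r,\theta-j\pi)$. Green's formula gives
$$Q_0(1_{\{\theta>j\pi\}}z_0,\psi_j)=-\int_{\{\theta=j\pi\}}\psi_j\,\partial_{\xi_3}z_0 .$$
By (S2), we can choose the signs so that these numbers are negative and bounded away from zero. So for small $\sigma$, and then small $\varepsilon$, we have $Q(\eta_\sigma(\vartheta-j\pi) z,\psi_j)\le-c$ on $S$.

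Set
$$u_a=bz+\beta\sum_jD_j\psi_j .$$
We use the identity $Q(bz)=\int|\nabla b|^2z^2-\int b^2zLz$. By (7) and (12), all terms in $Q(u_a)$ that contain $Lz$ are $o(1)|D|^2$. Thus, for fixed $\beta$ and $\sigma$,
$$Q(u_a)\le\big(C\sigma-2c\beta+C\beta^2+o(1)\big)|D|^2 .$$
Fix $\beta>0$ small, and then $\sigma$ small. With a new constant $c$,
$$Q(u_a)\le-c|D|^2.\tag{13}$$

Next we estimate the coupling with $f\in\mathcal E$. We have
$$Q(bz,f_\varepsilon)=\int\nabla b\cdot(z\nabla f_\varepsilon-f_\varepsilon\nabla z)-\int bf_\varepsilon Lz .$$
In the layer $|\vartheta-j\pi|\le\sigma$, replace $S$, $z$ and $f_\varepsilon$ by the tower, $z_0$ and $X_f(\gamma(s_j))\cdot\nu_0$. The first integrand becomes odd under the half-turn, so its integral vanishes. By the comparison estimates, the error is at most $C\varepsilon|D_j|\,\|f\|_{L^2}$. The part $r\ge R$ of the layer contributes an exponentially small amount.

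Lemma 6 also gives $|Q(\psi_j,f_\varepsilon)|\le C\varepsilon\|f\|_{L^2}$. Summing over the $O(1/\varepsilon)$ layers, and using (7) and (12) again,
$$|Q(u_a,f_\varepsilon)|\le C\varepsilon^{1/2}|D|\,\|f\|_{L^2}.$$
Together with (13) and Lemma 6, this yields
$$Q(u_a+f_\varepsilon)\le-c\big(|D|^2+\|f\|^2_{L^2}\big).$$
In particular the map $(a,f)\mapsto u_a+f_\varepsilon$ is injective. Finally, by (12),
$$\|u_a+f_\varepsilon\|^2_{L^2}\le C\big(\varepsilon^2|a|^2+\|f\|_{L^2}^2\big)\le C\big(|D|^2+\|f\|_{L^2}^2\big).\qquad∎$$

Let $\Pi$ be the $L^2$-orthogonal projection onto $\{z_1,\dots,z_m\}^\perp$.

**Corollary 10.** *With Dirichlet conditions, $\Pi L$ is invertible on $\{z_1,\dots,z_m\}^\perp$. The $L^2$-norm of its inverse is at most $C$.*

*Proof.* By Propositions 8 and 9, the eigenvalues of $-L$ satisfy
$$\lambda_{I+m(2N-1)}\le-c,\qquad\lambda_{I+2mN+1}\ge c.\tag{14}$$
So at most $m$ of them lie in $(-c,c)$. By (7), the self-adjoint operator $\Pi L\Pi$ differs from $L$ by an operator of norm $o(1)$. It therefore has at most $m$ eigenvalues in $(-c/2,c/2)$. The functions $z_1,\dots,z_m$ lie in its kernel and account for all of them. ∎

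## 5. Proof of Theorem B

In this section all norms and operators refer to the dilated metric $\varepsilon^{-2}g_\varepsilon$. The surfaces $S_t$ then have uniformly bounded geometry, up to the boundary, and embedded normal neighbourhoods of uniform width. Moreover:

- their area is $O(\varepsilon^{-2})$;
- $H=O(\varepsilon^{10})$, with all derivatives;
- the normal velocity in $t_i$ is $-z_i$;
- $\int|z_i|$ and $\int z_i^2$ are comparable to $\varepsilon^{-1}$.

The last property shows that $\Pi$ is uniformly bounded on $C^{0,1/2}$.

**The linear estimate.** Suppose $\Pi Lu=f$, where $u=\Pi u$ vanishes on the boundary. Corollary 10 gives
$$\|u\|_{L^2}\le C\varepsilon^{-2}\|f\|_{L^2}\le C\varepsilon^{-3}\|f\|_{C^0}.$$
We have $Lu=f+\sum c_iz_i$, where $c_i=\langle u,Lz_i\rangle/\|z_i\|_{L^2}^2$ satisfies $|c_i|\le C\|u\|_{L^2}$. Local Schauder estimates now give
$$\|u\|_{C^{2,1/2}}\le C\varepsilon^{-3}\|f\|_{C^{0,1/2}}.\tag{15}$$

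**Solving modulo the $z_i$.** The mean curvature of the normal graph of $u$ is
$$\mathcal H_t(u)=H+Lu+\mathcal R(u).$$
Here $\mathcal R(0)=0$ and, for small $u,u'$,
$$\|\mathcal R(u)-\mathcal R(u')\|_{C^{0,1/2}}\le C\big(\|u\|_{C^{2,1/2}}+\|u'\|_{C^{2,1/2}}\big)\|u-u'\|_{C^{2,1/2}}.$$
By (15), the map $u\mapsto-(\Pi L)^{-1}\Pi(H+\mathcal R(u))$ is a contraction of a ball of radius $C\varepsilon^7$. Its fixed point $u_t$ vanishes on the boundary and satisfies
$$\mathcal H_t(u_t)=\sum_i\tau_i(t)z_i,\qquad\langle u_t,z_i\rangle=0,\tag{16}$$
with $\tau_i=O(\varepsilon^7)$. By uniqueness and the implicit function theorem, the graphs $S_t'$ form a smooth family over the torus $(\mathbb R/2\pi\mathbb Z)^m$.

We also need to bound $\partial_tu_t$. Identify nearby surfaces $S_t$ by the normal flow in one coordinate $t_i$. The coefficients of $\mathcal H_t$ have bounded $t$-derivatives, $\partial_tH=O(\varepsilon^{10})$, and $\partial_tz_j=O(\omega)$ with derivatives.

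Differentiate (16). The second equation gives $(1-\Pi)\partial_tu_t=O(\varepsilon^7)$. The first gives $\Pi\,D\mathcal H_t(u_t)\,\partial_tu_t=O(\varepsilon^7)$. Since $D\mathcal H_t(u_t)=L+O(\varepsilon^7)$, estimate (15) yields
$$\|\partial_tu_t\|_{C^{2,1/2}}\le C\varepsilon^4 .$$
So the normal velocity of $S_t'$ in $t_i$ is $-z_i+O(\varepsilon^4)$.

**Choosing the phases.** Let $t$ be a critical point of $\operatorname{Area}(S'_t)$ on the torus. For each $i$, the first variation formula gives
$$0=\sum_j\tau_j\int_{S'_t}z_j\big(z_i+O(\varepsilon^4)\big)=\sum_j\tau_j\Big(\delta_{ij}\|z_i\|_{L^2}^2+O(\varepsilon^3)\Big).$$
This matrix is invertible, so all $\tau_j$ vanish. Thus $S_t'$ is minimal. It is embedded because $u_t$ is small, and it is smooth up to the boundary by elliptic regularity.

Put $S_N=\Phi_\varepsilon(S'_t)$. This surface is $g$-minimal and has the stated boundary, topology and limit. In the dilated metric the gap (14) has size $c\varepsilon^2$. Passing from $S_t$ to $S_t'$ changes the metric and the potential by $O(\varepsilon^7)$. So the gap persists, which gives the index bounds. ∎

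## 6. Proof of Theorem A

We construct a nondegenerate immersed minimal disc with a single double curve, lying in its interior.

**Two intersecting discs.** Enneper's surface
$$\mathsf E(w)=\operatorname{Re}\big(w-w^3/3,\ i(w+w^3/3),\ w^2\big)$$
is embedded for $|w|<\sqrt3$. Its normal satisfies $\nu_3=\pm(|w|^2-1)/(|w|^2+1)$.

Let $D=\{|w|\le3/2\}$. For small $h>0$, the translate $\mathsf E(D)+he_3$ is a normal graph over Enneper's surface, with height $h(\nu_3+O(h))$ in $C^1$. Hence $\mathsf E(D)$ and $\mathsf E(D)+he_3$ meet in exactly one closed curve, near $|w|=1$. The intersection is transverse.

**Joining them.** Let $K=D\cup[3/2,7/2]\cup(D+5)\subset\mathbb C$. Define
$$F(w)=\mathsf E(w)\ \text{ near }D,\qquad F(w)=\mathsf E(\bar w-5)+he_3\ \text{ near }D+5 .$$
Extend $F$ along the segment as a smooth regular embedded arc that meets $F(D)\cup F(D+5)$ only at its endpoints. To do so, continue the real axis a short distance on each Enneper surface, and join the ends outside a thin neighbourhood of $\mathsf E(D)$.

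Let $K'$ be $K$ with the two discs slightly enlarged. On these discs, $\Psi=F_x-iF_y$ is holomorphic with values in the punctured null cone
$$\{\Psi\in\mathbb C^3\setminus\{0\}:\Psi\cdot\Psi=0\}.$$
Extend $\Psi$ continuously along the segment, with values in this cone and with $\operatorname{Re}\Psi=F_x$. This is possible because the admissible imaginary parts form a circle at each point.

The map $(a,b)\mapsto(a^2-b^2,\,i(a^2+b^2),\,2ab)$ is a double covering of the cone by $\mathbb C^2\setminus\{0\}$. Since $K'$ is simply connected, $\Psi$ lifts to a pair $(a,b)$, continuous on $K'$ and holomorphic in its interior. The complement of $K'$ is connected. By Mergelyan's theorem, $a$ and $b$ are therefore uniform limits of polynomials on $K'$.

Let $\Psi_n$ be the resulting polynomial maps into the null cone, and put
$$F_n(w)=F(0)+\operatorname{Re}\int_0^w\Psi_n\,dw .$$
For large $n$, $F_n$ is a conformal minimal immersion near $K$. Moreover $F_n\to F$ smoothly near the two discs, and in $C^1$ on the segment.

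The maps $F_n|_K$ are thus locally injective on a uniform scale. Their double points must lie near those of $F|_K$. By transversality, for large $n$ these points form a single transverse double curve, whose preimages are interior to the two discs. Fix such an $n$.

On a small enough neighbourhood of $K$, the map $F_n$ has no other double points. Otherwise, pairs of additional double points would converge to a pair of points of $K$ with the same image. These two points are distinct, since $F_n$ is an immersion. So they lie over the double curve and are interior to $K$, a contradiction.

**Nondegeneracy.** Consider the Riemann map from the complement of $K$ to the exterior of the unit disc. The level curves of its modulus are analytic Jordan curves. They bound a strictly nested family of closed discs that decreases to $K$.

By strict domain monotonicity, each Dirichlet eigenvalue of the Jacobi operator vanishes on at most one disc of the family. We may therefore choose a disc $\Omega$ of the family, close to $K$, on which no eigenvalue vanishes.

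Then $\Gamma_0=F_n(\partial\Omega)$ is a regular analytic Jordan curve, and $F_n|_\Omega$ satisfies the hypotheses of Theorem B with $m=1$. By the implicit function theorem, every smooth curve $\Gamma$ that is $C^3$-close to $\Gamma_0$ bounds a $C^2$-close minimal disc, smooth up to the boundary. That disc satisfies the same hypotheses.

**Topology.** Theorem B gives connected embedded minimal surfaces $S_N$ with boundary $\Gamma$ and $\chi(S_N)=1-2N$. It remains to check orientability.

The surface $S_N$ consists of a closed-up Scherk tower, two inner discs, and one outer piece. The outer piece is attached to two adjacent wings. On adjacent wings, the Scherk normals either both point into the wedge between them or both point out of it. Because we used $\bar w$ on the second disc, the normal of the oriented disc $\Omega$ has the same property on its two outer half-sheets. So the orientations match.

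Hence $S_N$ is orientable. It has one boundary component, so its genus is $N$. ∎

## 7. Proof of Theorem C

Since $H_1(M;\mathbb Z/2)=0$, the manifold $M$ and all closed embedded surfaces in it are orientable. Since $\operatorname{Ric}>0$, any two closed minimal surfaces intersect [Fr]. In particular, closed embedded minimal surfaces are connected.

A generic metric has the following three properties.

1. No closed embedded minimal surface has a nonzero Jacobi field [W1].
2. Any two distinct closed embedded minimal surfaces are transverse [W2, Theorem 1].
3. There are closed embedded minimal surfaces $\Sigma_1,\Sigma_2,\dots$ such that the normalized area measure of $\Sigma_1+\dots+\Sigma_q$ converges to the normalized volume as $q\to\infty$ [MNS].

White states property 2 within each conformal class. The exceptional set of metrics is analytic and so has the Baire property. By the Kuratowski–Ulam theorem, it is meagre in the space of all metrics.

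Let $S_1,\dots,S_q$ be closed embedded minimal surfaces, with $q\geq2$ and $S_1\ne S_2$. Other repetitions are allowed. We claim that $S_1+\dots+S_q$ is a varifold limit of embedded minimal surfaces whose genus tends to infinity.

For $q=2$, apply Theorem B to $S_1\sqcup S_2$. Its hypotheses hold by properties 1 and 2.

For the inductive step, let $T_n\to S_1+\dots+S_{q-1}$ with genus tending to infinity. For large $n$ we have $T_n\ne S_q$, so Theorem B applies to $T_n\sqcup S_q$. A diagonal sequence proves the claim.

By property 3 there are two distinct closed embedded minimal surfaces $S_1,S_2$. Let $T$ be any finite sum of closed embedded minimal surfaces. Apply the claim to $S_1+S_2+pT$ and let $p\to\infty$. The normalized area measure of $T$ is then a limit of measures $\mu_{S}$, with $S$ connected, embedded and minimal, and with area tending to infinity.

The normalized measures of such sums $T$ are dense in the closed convex hull in Theorem C. One more diagonal argument proves the theorem. The normalized volume belongs to that hull by property 3. ∎
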